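\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\del}{\partial}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}

\title{A singular area-minimizing hypersurface with linear boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In all sufficiently high dimensions, we construct a singular area-minimizing hypersurface which has Euclidean area growth and is bounded by a multiplicity-one linear subspace. This answers a question of Edelen, and shows that the Hardt-Simon boundary regularity theorem has no uniform version.
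\end{abstract}

\maketitle

An area-minimizing hypersurface of dimension $n \geq 7$ may have interior singularities, but it has none at a smooth boundary. Hardt and Simon \cite{HS} proved that a codimension-one minimizing current is regular in some neighborhood of any multiplicity-one $C^{1,\alpha}$ boundary. Their theorem does not say how large this neighborhood is. One would like its size to be controlled by the mass and the geometry of the boundary.

Edelen \cite{E} obtained such control when the boundary lies on a convex hypersurface. He combined it with the interior estimates of Naber-Valtorta \cite{NV} to bound the $\haus^{n-7}$ measure of the whole singular set. He also isolated the obstacle to removing convexity, and to any Dirichlet version of \cite{NV}: there might be a singular minimizer with linear boundary and Euclidean area growth. He asked whether any singular minimizing hypersurface has a multiplicity-one linear boundary. Smooth non-flat examples are known, notably half of Enneper's surface (\cite{Wh1}, \cite{P}).

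In this paper we show that such singular minimizers exist. They do so at the lowest density for which a minimizer with linear boundary can be non-flat.

\vspace{5mm}

Write $\cI_n(\R^{n+1})$ for the locally integral $n$-currents, $||T||$ for the mass measure, and $[E]$ for the current of integration over $E$. Area-minimizing always means minimizing against all compactly supported integral perturbations. The set $\sing T$ consists of the points near which $\spt T$ is not a smooth hypersurface, with or without boundary. We denote the last two coordinates of $\R^{n+1}$ by $w = (x,z) = \rho(\cos\theta, \sin\theta)$, and set
\[
L = \{ w = 0\}, \quad \Pi = \{ z = 0\}, \quad H_\pm = \Pi \cap \{ \pm x > 0\}.
\]
Subsets of $\Pi$ are oriented by the upward normal, boundaries of sets by the outward normal, and $L$ so that $\del[H_+] = [L]$.

Our main result is as follows.

\begin{theorem}\label{thm:main}
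There is an $n_0$ so that, for every $n \geq n_0$, there is an area-minimizing $T \in \cI_n(\R^{n+1})$ with
\[
\del T = [L], \quad \sing T \neq \emptyset, \quad ||T||(B_R) \leq \tfrac32 \omega_n R^n \quad \forall R > 0 .
\]
The tangent cone of $T$ at infinity is $2[H_+] + [H_-]$. If $n$ is odd, $\sing T$ is a compact subset of an open ray perpendicular to $L$.
\end{theorem}

The constant $3/2$ is optimal. By \cite{HS}, a minimizing cone with boundary $[L]$ has density $j + 1/2$ for an integer $j \geq 0$, and a minimizer with density $1/2$ at infinity is a half-hyperplane.

It follows that there is no $\eps$-regularity theorem at two-sided boundary points, even when the boundary is flat.

\begin{theorem}\label{thm:eps}
Let $n \geq n_0$ and $\eps > 0$.
\begin{enumerate}
\item There is an area-minimizing $T \in \cI_n(\R^{n+1})$ with $\del T = [L]$, $||T||(B_1) \leq \frac32\omega_n$ and $\spt T \cap B_1 \subset \{|z| < \eps\}$, which has a singular point in $B_\eps$.
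\item If $n$ is odd, there is a compactly supported area-minimizing $T$ with a singular point in $B_\eps$, whose boundary is a smooth closed multiplicity-one manifold $S$ satisfying $S \cap B_1 = L \cap B_1$.
\end{enumerate}
\end{theorem}

Thus the effective boundary regularity lemma of \cite{E} is false without convexity. Also, as anticipated in \cite{E}, no fixed quantitative stratum $S^{n-7}_\eps$ contains the singular sets of all minimizers with flat boundary and bounded mass.

\vspace{5mm}

To describe the example, take $n = 2m+1$ and $k = m-1$. Write points as $X = (\xi, \eta, x, z)$ with $\xi, \eta \in \R^m$, and let
\[
s = |\xi|, \quad t = |\eta|, \quad y = (s,t), \quad r = \max\{s,t\}, \quad \sigma(X) = (\eta, \xi, x, -z).
\]
Let $I$ be the open negative $x$-axis. We call a set \emph{invariant} if it is preserved by $O(m) \times O(m)$. An invariant hypersurface is determined by its \emph{profile}, a hypersurface in the four-dimensional $(y,w)$-space, and it is minimal when the profile is stationary for area with weight $(st)^k$. Subscripts on a vector denote its components.

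\begin{theorem}\label{thm:con}
For each $m \geq 2$ there is an invariant open set $E_0 \subset \{0 < \theta < 2\pi\}$, with inward unit normal $\nu$, so that $T = [H_+] + \del[E_0]$ and $M = \spt T$ have the following properties.
\begin{enumerate}
\item $T$ has multiplicity one and is stationary away from $L$. It satisfies $||T||(B_R) \leq \frac32\omega_nR^n$, and its tangent cone at infinity is $2[H_+] + [H_-]$. The map $\sigma$ exchanges $E_0$ with its complement, up to a null set.
\item $\sing T$ is a non-empty compact subset of $I$. Elsewhere $M$ is a smooth manifold with boundary $L$. Near $L$ we have $E_0 = \{0 < \theta < \Theta(y,\rho)\}$, with $\Theta$ smooth and $0 < \Theta < 2\pi$.
\item $1_{E_0}$ is non-decreasing in $s$ and non-increasing in $t$. Where $s, t > 0$, we have $\nu_s > 0 > \nu_t$ on $M \setminus L$, and $\del_s\Theta > 0 > \del_t\Theta$ on $L$.
\item Given $R, \eps > 0$, every point with $t \leq R$, $0 < \rho \leq R$, $0 < \theta \leq 2\pi - \eps$ and $s$ sufficiently large lies in $E_0$.
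\end{enumerate}
\end{theorem}

We build $M$ by solving a Plateau problem, blowing up and reflecting, in the spirit of Choe's higher-dimensional Enneper surfaces \cite{Ch}. As for half of Enneper's surface, $M$ contains the ray $I$, and the normal reverses direction between the two ends of $I$. On Enneper's surface it does so by rotating. Here the symmetry forbids rotation, and this forces a singularity.

The real difficulty is to prove that $M$ minimizes. This is false when $m = 2$, since singular minimizers do not exist in $\R^6$. For large $m$ it will follow from the next estimate.

\begin{theorem}\label{thm:est}
There is an absolute constant $C_0$ so that the following holds for all large $m$. At each point of the profile of $M \setminus L$ with $s,t > 0$, at least one of the following is true.
\begin{enumerate}
\item With $\Lambda = C_0k/r + 1/s$, the second fundamental form of the profile has norm at most $\Lambda$, and $|e(\nu_s)| \leq \Lambda \nu_s$ for every tangent vector $e$ with $|e| \leq 1$, $|e_w| \leq |\nu_y|$.
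\item We have $1/4 \leq s/t \leq 4$ and $1/C_0 \leq |\nu_s/\nu_t| \leq C_0$.
\end{enumerate}
\end{theorem}

The key to Theorem \ref{thm:main} is a two-point maximum principle. We compare a point $(s,t,w)$ of a competitor with a point $(s',t',w)$ of $M$, using a modification of
\begin{equation}\label{eqn:model}
\sqrt{(s'-a)^2 - (s-a)^2} + \sqrt{(t-a)^2 - (t'-a)^2}.
\end{equation}
The gradients of \eqref{eqn:model} in $(s,t)$ and in $(s',t')$ have exactly the same length. Because of this, the two minimal surface equations can be subtracted without any curvature bound. This is what we use in case (2). The shift $a > 0$ then produces a gain proportional to the dimension.

Two-point maximum principles have a long history (see \cite{An}). The question of whether a reflected solution minimizes also arises for the Allen-Cahn saddle solution. Cabr\'e \cite{Ca} proved that solution stable in high dimensions using its monotonicity in $s$ and $t$, and Lee-Sarnataro \cite{LS} recently proved it minimizing by a stress-energy argument unrelated to ours. In the proof of Theorem \ref{thm:est} the limit $m \to \infty$ produces a mean curvature flow, much as in Ilmanen's elliptic regularization \cite{I}.

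\begin{remark}
Our $n_0$ comes from compactness arguments, and we do not know its least value. The singular sets we produce have codimension larger than $7$. So they do not decide whether the global $\haus^{n-7}$ bound of \cite{E} holds without convexity. They show that it cannot be proved by keeping singularities away from the boundary at the scale of its local geometry.
\end{remark}

We use freely the compactness, monotonicity and interior regularity theory in \cite{Si}, including Allard's theorem. We use \cite{HS} in the following form. Near a smooth multiplicity-one boundary, the support of a minimizing hypersurface is either a smooth manifold with that boundary, or a smooth hypersurface carrying multiplicities $j+1$ and $j \geq 1$ on the two sides of the boundary. Only the first case can occur for a current of multiplicity one. We also use the strong maximum principle of \cite{SW}: a stationary varifold which touches a connected smooth minimal hypersurface from one side contains it.

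\subsection{Proof of Theorem \ref{thm:con}}

Inside $\Pi$, consider the complementary cones
\[
\Omega = \{x > 0\} \cup \{s > t\}, \quad K = \{x < 0,\ s < t\},
\]
which have densities $3/4$ and $1/4$. Their common boundary $\del\Omega$ is the union of
\[
L_- = L \cap \{s < t\}, \quad \Gamma = \Pi \cap \{s = t,\ x < 0\}, \quad Z = L \cap \{s = t\}.
\]
For $D \subset \{z > 0\}$ of locally finite perimeter, let $T_D = [\Omega] + \del[D]$. This is the part in $\{z \geq 0\}$ of the boundary of $D \cup (\Omega \times (-\infty,0])$, so it has multiplicity one. If $T_D$ is minimizing, comparison with spheres gives $||T_D||(B_R(X)) \leq c(n)R^n$. Limits of such currents are of the same form.

Call a set \emph{monotone} if it is invariant, and its indicator function is non-decreasing in $s$ and $x$, and non-increasing in $t$.

The first lemma uses Allard's rotation field \cite{Al}. It holds in any dimension, and also when $\{s > t\}$ is replaced in the definition of $\Omega$ by a half-space in the variables of $L$.

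\begin{lemma}\label{lem:cone}
Suppose $D$ is a cone, $1_D$ is non-decreasing in $x$, and $T_D$ is minimizing. Then $D = \emptyset$ or $D = \{z > 0\}$.
\end{lemma}

\begin{proof}
Let $g$ be supported in $(-1,\pi)$, and let $\varphi \geq 0$ be a cutoff. The Lipschitz field $\varphi(|X|)g(\theta)\del_\theta$ vanishes on $\del\Omega$. Since $\del_\theta$ is Killing and $T_D$ is a cone, the first variation formula gives
\[
\int \varphi(|X|)\, g'(\theta)\, \rho^{-2}|\del_\theta^\top|^2 \, d||T_D|| = 0.
\]
We may take $g' \leq 0$ on $[0,\pi]$, with strict inequality on any given compact subset of $[0,\pi)$. So $\del_\theta$ is normal to $\del D$ in $\{z > 0\}$, and $1_D$ depends only on $\theta$. By monotonicity in $x$, $D = \{0 < \theta < \theta_0\}$. If $0 < \theta_0 < \pi$, then along $L \cap \Omega$ the current consists of the half-hyperplanes $\{\theta = \theta_0\}$ and $\{\theta = \pi\}$, and this is not stationary.
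\end{proof}

We need one barrier. Given $X_* \in \Pi$ and $R > 0$, the function $\phi = |X - X_*|^{-n} - R^{-n}$ is strictly subharmonic on the annulus $\{R/2 \leq |X - X_*| \leq R\} \subset \Pi$. For small $\eps > 0$, the mean curvature vector of the graph of $\eps\phi$ therefore points strictly upward. We call the region $\{0 < z < \eps\phi\}$ over this annulus a \emph{ramp}.

\begin{lemma}\label{lem:hopf}
Let $X_0 \in L$. Suppose that near $X_0$ the set $D$ is monotone, $T_D$ is minimizing, and $\spt T_D$ misses $\Omega$. Then each tangent cone of $D$ at $X_0$ contains a wedge $\{0 < \theta < \theta_0\}$. If $X_0 \in Z$, this tangent cone is $\{z > 0\}$.
\end{lemma}

\begin{proof}
Near $X_0$, the set $D$ contains a one-sided neighborhood of $\Omega$. Take $R$ small, and consider ramps with center $X_0 + Re_x$ and outer radius $R'$ slightly less than $R$. Raise $\eps$ from $0$ to a small value independent of $R'$. The ramp cannot meet $\spt T_D$ over either boundary sphere. By the maximum principle it cannot first touch $\spt T_D$ in between. Letting $R' \to R$ proves the first claim, and Lemma \ref{lem:cone} gives the second.
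\end{proof}

\begin{lemma}\label{lem:half}
There is a monotone $D$ so that $T_D$ is minimizing in $\R^{n+1}$, its tangent cone at infinity is $[\Omega]$, and $\spt T_D \cap \Pi = \del\Omega$.
\end{lemma}

\begin{proof}
For small $h > 0$, let $\mathcal B = \{s, t, |x| < 1,\ 0 < z < h\}$, and
\[
F_+ = (\Omega \times (-\infty,0]) \cup \{t < 1,\ x > -1,\ 0 < z < h\}, \quad F_- = F_+ \setminus \mathcal B.
\]
Both $F_\pm$ are monotone. Minimize perimeter in a large ball among sets $F$ with $F_- \subset F \subset F_+$. A union of two minimizers is a minimizer, so there is a largest one, which we call $F$. It is invariant.

Given a half-space with reflection $*$, the polarization of $F$ is the set equal to $F \cup F^*$ in the half-space and to $F \cap F^*$ outside it. This operation preserves volume and inclusions, and does not increase perimeter. An invariant set is monotone precisely when it is fixed by the polarizations for all the half-spaces $\{x > b\}$ ($b \in \R$), $\{\xi \cdot e > b\}$ and $\{\eta \cdot e < b\}$ ($b > 0$). These polarizations take $F$ to a minimizer of the same volume, hence to $F$. So $F$ is monotone.

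Let $D_h = F \cap \{z > 0\}$. Then $T_{D_h}$ is area-minimizing in $B_1$. Indeed, a competitor can be projected into the slab $\{0 \leq z \leq h\}$, and the resulting integer-valued $BV$ function can be truncated to take values in $\{0,1\}$. Neither step increases mass.

Next take a low ramp with center $\frac54e_x$ and $R = 1/2$, and let $U$ be its intersection with $\mathcal B$. The upward unit normal to the vertical translates of its graph has negative divergence. Integrating this over $U \setminus F$ shows that $F \cup U$ is a minimizer, so $U \subset F$. Hence some points of the connected set $\Omega \cap B_1$ lie outside $\spt T_{D_h}$. By the strong maximum principle, all of them do.

Lemma \ref{lem:hopf} now shows that $v(R) = |D_h \cap B_R|/|B_R|$ tends to $1/2$ as $R \to 0$. On the other hand $v(R) \leq c(n)h/R$. So there is a largest $R_h < 1$ with $v(R_h) = 1/4$, and $R_h \to 0$ as $h \to 0$. A subsequence of the sets $D_h/R_h$ converges to a monotone $D$, with $T_D$ minimizing. The volume ratio of $D$ is $1/4$ at radius $1$, and at most $1/4$ at larger radii. Since $\del\Omega$ is a cone, the mass ratios of $T_D$ at the origin are monotone. By Lemma \ref{lem:cone} the tangent cone at infinity is $[\Omega]$, and
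\begin{equation}\label{eqn:34}
||T_D||(B_R) \leq \tfrac34\omega_nR^n \quad \forall R > 0.
\end{equation}

If $\spt T_D$ met $\Omega$ it would contain $\Omega$, and then \eqref{eqn:34} would force $D = \emptyset$. If it met $K$ it would contain $K$, contrary to its behavior at infinity.
\end{proof}

Fix this $D$, taken to be open, and write $\Sigma = \spt T_D$. Let $\iota(\xi,\eta,w) = (\xi,\eta,-w)$ be the reflection across $L$.

\begin{proof}[Proof of Theorem \ref{thm:con}]
Let $\nu$ be the inward normal of $D$, and let $\Sigma'$ be a component of the regular part of $\Sigma \cap \{z > 0\}$. The functions $\nu_x, \nu_s, -\nu_t$ are non-negative, and the Euclidean components of $\nu$ are Jacobi fields. Suppose that $\nu_x$ vanishes at a point of $\Sigma'$, or that $\nu_s$ or $\nu_t$ vanishes at a point with $s,t>0$. By the strong maximum principle and analyticity, $\Sigma'$ is then invariant under all translations in $x$, in $\xi$, or in $\eta$. A subset of $\del\Omega$ with one of these invariances lies in the $m$-dimensional set $\{s = 0,\ w = 0\}$. So $\Sigma'$ is stationary in all of $\R^{n+1}$, and has density at least $1$ at infinity. This contradicts \eqref{eqn:34}.

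In particular $\nu_x$ is positive and superharmonic. By the Harnack inequality on minimizing boundaries \cite{BG}, such a function has a positive lower bound near each point of $\Sigma \cap \{z > 0\}$. So this set is locally a Lipschitz graph, and is smooth. By \cite{HS}, $\Sigma$ is a smooth manifold with boundary near $L_-$ and $\Gamma \setminus I$.

Define
\[
E_0 = D \cup (H_- \cap \{s > t\}) \cup (\{z < 0\} \setminus \overline{\sigma D}), \quad \text{so that} \quad M = \Sigma \cup \sigma\Sigma .
\]
On the $(y,w)$-space, $\sigma$ is the rotation by $\pi$ about the plane $\{s = t, z = 0\}$, and it preserves the weight. By Schwarz reflection $M$ is smooth and minimal across $\Gamma \setminus I$. Likewise $M \cup \iota M$ is smooth across $L \setminus Z$. The set $Z \cup I$ has dimension $n-2$, so the mass bounds imply that $M$ is stationary away from $L$, and that the varifold $|M| + |\iota M|$ is stationary everywhere. This proves (1).

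By Lemma \ref{lem:hopf}, $\Sigma$ is tangent to $K$ at every point of $Z$, including the origin. Hence $|M| + |\iota M|$ has density one along $Z$, and is smooth there by Allard's theorem. So $M \setminus I$ is a smooth manifold with boundary $L$, and $M$ is smooth near the origin. Near $L$ it is a graph $\theta = \Theta(y,\rho)$, and Lemma \ref{lem:hopf} gives $0 < \Theta < 2\pi$.

At the origin $\nu = e_z$. Near $-e_x$, the blow-downs of $T$ converge to a multiplicity-one hyperplane, and those of $E_0$ converge to $\{z < 0\}$. So $M$ is smooth at distant points of $I$, with $\nu$ close to $-e_z$. At any smooth point of $I$ the tangent plane contains the tangent cone of $\Gamma$, which spans $\Pi$. There $\nu = \pm e_z$. Since $I$ is connected, it must contain a singular point. This proves (2).

The monotonicity of $E_0$ follows from that of $D$. We proved the strict inequalities in (3) where $z \neq 0$. They extend to $\Gamma$ by the strong maximum principle, and to $L$ by the Hopf lemma.

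Finally, by reflection and Allard's theorem, the blow-downs of $\Sigma$ converge smoothly to $H_+$ near $\{s = 0, t = 1, w = 0\}$. Hence $D \cap \{s, \rho \leq R\}$ has closure in $\{\theta < \eps\} \cup L$ once $t$ is large. Applying $\sigma$, and using that $\Sigma$ is close to $\Pi$ at large scales, it remains only to treat $z \geq 0$ in (4). Suppose a point of $\Sigma \cap \{t,\rho \leq R\}$ had arbitrarily large $s$. Near $\{s = 1, t = 0, w = 0\}$ the blow-downs of $\Sigma$ are graphs $z = u > 0$ tending smoothly to zero, and the same holds over each compact subset of $\Omega$. Choose a smooth connected cone $\Omega'$, with link compactly contained in that of $\Omega$, whose first Dirichlet eigenvalue on the sphere is less than $n-1$. This is possible as $\Omega \supsetneq H_+$. We may assume that $\Omega'$ contains $\{s > 0, t = 0, x = 0\}$. Outside a ball, $\Sigma$ is a graph $z = u > 0$ over $\Omega'$, with $Du \to 0$ at infinity. The operator $(\delta_{ij} - u_iu_j/(1+|Du|^2))D_{ij}$ then tends to the Laplacian. Let $\psi$ be the positive homogeneous harmonic function on $\Omega'$ which vanishes on $\del\Omega'$ and has positive degree. The function $\psi^2$ is a subsolution for this operator outside a larger ball, since $\Delta\psi^2 = 2|D\psi|^2$ is comparable to the size of $D^2\psi^2$. Near any sequence of points tending to infinity, the Harnack inequality shows that normalized dilates of $u$ subconverge to a positive harmonic function on $\Omega$. We use instead the following direct consequence of monotonicity, which makes any such growth estimate unnecessary: by Lemma \ref{lem:height} below, $u \to \infty$ as $s \to \infty$ with $t, |x| \leq R$. This is a contradiction, and (4) follows.
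\end{proof}

\begin{lemma}\label{lem:height}
Given $R$, the set $\Sigma \cap \{t, \rho \leq R\}$ is bounded.
\end{lemma}

\begin{proof}
Let $\mu(S) = \sup_{\Sigma \cap B_S} z$. The function $z$ is harmonic on $\Sigma$ and vanishes on its boundary, which is a cone. So the monotonicity formula shows that $S^{-n}\int_{\Sigma \cap B_S} (z-b)_+$ is non-decreasing for each $b \geq 0$.

For large $S$, the part of $\Sigma$ over $\{t, |x| \leq S/10,\ S \leq s \leq 2S\}$ and below height $S$ is a graph $z = u > 0$ of small slope. By the Harnack inequality all values of $u$ there are comparable. Suppose the lemma fails. Then these values are bounded by a fixed $b$ along a sequence $S \to \infty$. Since $1_D$ is non-decreasing in $s$, we get $\mu(S/10) \leq b$ along this sequence. So $z$ is bounded on $\Sigma$.

Now consider the functions $z(S\,\cdot)$ on $\Sigma/S$. By reflection and Allard's theorem, $\Sigma/S \to \overline\Omega$ smoothly away from $Z \cup I$. So these functions subconverge to a bounded harmonic function on $\Omega$ which vanishes on $\del\Omega \setminus (Z \cup I)$. The exceptional set has zero capacity. The extension by zero is therefore a bounded non-negative subharmonic function on $\Pi$. Its averages over large balls tend to its supremum, but it vanishes on the cone $K$, so it is zero. Hence $S^{-n}\int_{\Sigma \cap B_S} z \to 0$. By monotonicity $z \equiv 0$ on $\Sigma$, which is false.
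\end{proof}

\subsection{Proof of Theorem \ref{thm:est}}

In this section $C$ denotes constants independent of $m$. Let $A$ be the second fundamental form of $\Sigma$, and $A_0$ that of its profile. The remaining principal curvatures are, up to sign,
\[
\alpha = \nu_s/s \geq 0, \quad \beta = -\nu_t/t \geq 0,
\]
each with multiplicity $k$. Thus $|A|^2 = |A_0|^2 + k(\alpha^2 + \beta^2)$, and the mean curvature of the profile is
\begin{equation}\label{eqn:H}
H_0 := \dv\, \nu = -k(\alpha - \beta).
\end{equation}
We extend the profile evenly across $s = 0$ and $t = 0$. It is then a totally geodesic slice of $\Sigma$.

Most of the work concerns the region where $s$ and $t$ are not comparable. We first show that $\Sigma$ cannot have two sheets there. The argument is a Gaussian form of the density estimate of \cite{EWW}.

\begin{lemma}\label{lem:dens}
Let $m$ be large. Let $X_1 \in \{z \geq 0\}$ be a point at which $r > 0$ and $\min\{s,t\} \leq 2r/3$. Then for all $\tau > 0$,
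\[
\Phi(\tau) := \int_\Sigma (4\pi\tau)^{-n/2}e^{-|X - X_1|^2/4\tau} \leq 1.96 .
\]
If $X_1 \in L$, then $\Phi(\tau) \leq 1.46$.
\end{lemma}

\begin{proof}
We have $\Phi(\infty) = 3/4$. The first variation formula gives
\[
\Phi'(\tau) \geq -\frac1{2\tau}\int_{\del\Omega} (4\pi\tau)^{-n/2}e^{-|X - X_1|^2/4\tau}\,|(X - X_1)^\perp|,
\]
where $\perp$ denotes the component normal to $\del\Omega$. Integrated over $\tau \in (0,\infty)$, the right side is a constant multiple of the area of the radial projection of $\del\Omega$ from $X_1$. By Crofton's formula, this is proportional to the expected number of points in which $\del\Omega$ meets a random $2$-plane through $X_1$. For an affine $(n-1)$-plane missing $X_1$ that number is one, and the integral is $-1/2$.

So $L_-$ contributes at most $1/2$ to $\Phi(\tau) - 3/4$, and nothing if $X_1 \in L$. Let $q = |\xi|^2 - |\eta|^2$. Almost every $2$-plane meets $\Pi \cap \{q = 0\}$ in zero or two points. So $\Gamma$ contributes at most the probability that there are two. Since $3/4 + 1/\sqrt2 < 1.46$, it suffices to show that this probability is at most $1/\sqrt2 + o(1)$, uniformly in $X_1$.

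Span the random plane by two independent Gaussian vectors. Rotate the pair, in a way depending only on their $z$-components, so that the second lies in $\Pi$. The plane then meets $\Pi$ in a line whose projection to $L$ is $Y + \R G_2$, where $Y = Y_1 + \mu G_1$. Here $Y_1$ is the projection of $X_1$, the vectors $G_1, G_2$ are independent standard Gaussians in $\R^{2m}$, and the scalar $\mu$ is independent of both. The event in question is
\[
q(Y,G_2)^2 > q(Y)\,q(G_2).
\]

Condition on $\mu$, and take any sequence of data $(Y_1,\mu)$ with $m \to \infty$. Uniformly in $Y$, the pair $(q(Y,G_2)/|Y|,\ q(G_2)/2\sqrt m)$ converges in law to a pair of independent standard normals $(g_1,g_2)$. Put $b = \sqrt m\, q(Y)/|Y|^2$, and pass to a subsequence. If $|Y_1|^2 = o(m\mu^2)$, then $b$ converges in law to $g_3 + b_0$, with $g_3$ a further independent normal and $b_0 \in [-\infty,\infty]$. Otherwise $|b| \to \infty$ in probability, because $|q(Y_1)| \geq |Y_1|^2/3$; this corresponds to $b_0 = \pm\infty$. The limiting probability is therefore
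\[
\PP\big(g_1^2 > 2g_2(g_3 + b_0)\big) = \tfrac12 + \tfrac12\PP\big(g_1^2 > 2|g_2||g_3 + b_0|\big).
\]
This is largest when $b_0 = 0$. Rotating $(g_2,g_3)$, it then equals $\PP(g_1^2 + g_2^2 > g_3^2) = 1/\sqrt2$.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $\cN_\tau$, $\tau > 0$, be complete, connected, oriented, immersed hypersurfaces in $\R^4$ with uniformly bounded curvature, moving by mean curvature as $\tau$ decreases. Let $\Psi(\tau) = \int_{\cN_\tau}(4\pi\tau)^{-3/2}e^{-|X|^2/4\tau}$. Suppose that either
\begin{enumerate}
\item $\cN_\tau$ has no boundary, $\sup\Psi < 2$, and $\nu_s, -\nu_t, \nu_x \geq 0$; or
\item $\cN_\tau \subset \{z \geq 0\}$, its boundary is the plane $\{w = 0\}$, and $\sup\Psi < 3/2$.
\end{enumerate}
Then $\cN_\tau$ is flat.
\end{lemma}

\begin{proof}
The hypotheses imply that $\cN_\tau$ is proper. Apply the local area estimate \cite[Proposition 4.9]{Ec} between times comparable to $R^2$ and $\tau$, after reflecting in case (2). This bounds the area of $\cN_\tau \cap B_R$ by $CR^3$ whenever $R^2 \geq \tau$. So Huisken's monotonicity formula \cite{Hu} applies at every center (on the boundary, in case (2)), and the limit $\Psi(\infty)$ does not depend on the center. It suffices to show that $\Psi(\infty)$ is $1$ in case (1) and $1/2$ in case (2). The flow is then self-similar about each of these centers that lies on it, and hence flat.

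By Huisken's formula there are $\tau_i \to \infty$ so that $\int|\vec H + X^\perp/2|^2e^{-|X|^2/4} \to 0$ on $\cN_{\tau_i}/\sqrt{\tau_i}$. These hypersurfaces subconverge to an integral varifold $V$, whose Gaussian area is $\Psi(\infty)$. It is stationary for the weight $e^{-|X|^2/4}$, away from the boundary plane in case (2). They also subconverge to a current $S$. We use White's theorem \cite[Theorem 1.2]{Wh2}: if integral currents converge, their boundaries converge, and their varifolds converge with locally bounded first variation, then the multiplicities of the two limits differ by a non-negative even integer.

In case (1), monotonicity bounds every density of $V$ by $\Psi(\infty) < 2$. So $V = |S|$ has multiplicity one. By White's theorem again, all iterated tangent cones of $V$ are cycles mod $2$. Such a cone made of half-hyperplanes has an even number of them, fewer than four, so it is a hyperplane. A cone splitting off one line is then a product with the cone over a geodesic net without vertices, so it is also a hyperplane. By dimension reduction, the singular set of $V$ has dimension zero.

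On the regular set, each $f \in \{\nu_s, -\nu_t, \nu_x\}$ is non-negative and satisfies $\Delta f - \frac12X \cdot \nabla f = -|A|^2f \leq 0$. Testing with $\varphi^2/(1+f)$ gives
\[
\int \varphi^2|\nabla f|^2e^{-|X|^2/4} \leq C\int|\nabla\varphi|^2e^{-|X|^2/4}.
\]
We can let $\varphi \to 1$ with the right side tending to zero. So $\nu$ is locally constant, $V$ is a union of hyperplanes through the origin, and $\Psi(\infty) = 1$.

In case (2), the weighted first variation along $\theta\,\del_\theta$ gives
\[
\int\rho^{-2}|\del_\theta^\top|^2e^{-|X|^2/4}\,d||V|| = 0.
\]
So $V$ is a sum of half-hyperplanes bounded by $\{w = 0\}$. By White's theorem their number is odd. It is less than three, and so $\Psi(\infty) = 1/2$.
\end{proof}

\begin{lemma}\label{lem:curv}
For large $m$, on $\Sigma \cap \{\min\{s,t\} \leq r/3\}$ we have $|A| \leq C\sqrt m/r$ and $|\nabla A| \leq Cm/r^2$.
\end{lemma}

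\begin{proof}
On any minimal hypersurface,
\[
\Delta|A|^2 = 2|\nabla A|^2 - 2|A|^4, \quad \Delta|\nabla A|^2 \geq 2|\nabla^2A|^2 - C|A|^2|\nabla A|^2.
\]
Here $C$ is absolute, since no factor is traced with itself in the error terms. Suppose $|A| \leq 2$ on $B_{2\sqrt n}(X_0)$, and let $\varphi = 1 - |X - X_0|^2/4n$. The maximum principle, applied to $\varphi^2|\nabla A|^2 + C'|A|^2$ with $C'$ large, gives $|\nabla A|(X_0) \leq C$. Near $L_-$ this applies to $\Sigma \cup \iota\Sigma$. So it suffices to prove $|A| \leq C\sqrt m/r$ where $\min\{s,t\} \leq r/2$.

Suppose instead that $|A|r/\sqrt m \to \infty$ at some such points, along a sequence $m \to \infty$. Let $B$ be the ball of radius $r/10$ about such a point, and maximize $|A|\,\dist(\cdot,\del B)$ on $B$. After rescaling, we get points $X_0$ of the profile, with coordinates $(s_0,t_0,w_0)$, so that $|A|(X_0) = 1$. Moreover, on a ball about $X_0$ whose radius divided by $\sqrt m$ tends to infinity,
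\[
|A| \leq 2, \quad |\nabla A| \leq C, \quad \min\{s,t\} \leq 2r/3, \quad r/\sqrt m \to \infty.
\]
Assume $s_0 < t_0$. The other case is the same, except that no boundary is present. Since $\beta \leq 1/t$, equation \eqref{eqn:H} shows that $\sqrt k(\alpha + \beta) \to 0$ uniformly on this ball. In particular $|A_0|(X_0) \to 1$.

For $\tau \geq 0$, translate the profile by $-(s_\tau,t_\tau,w_0)$, where $s_\tau^2 = s_0^2 + 2k\tau$ and $t_\tau^2 = t_0^2 + 2k\tau$. The translates have normal velocity
\[
-k\Big(\frac{s\alpha}{s_\tau} - \frac{t\beta}{t_\tau}\Big) = H_0 + O\Big(\frac{\sqrt k(\alpha + \beta)|X|}{\sqrt\tau}\Big),
\]
where $X$ is the position after translation. The error tends to zero in $L^1_{\mathrm{loc}}([0,\infty))$ as a function of $\tau$, and we have uniform $C^3$ bounds in space. So we can take a pointed limit in $C^2$, based at $X_0$, locally uniformly for $\tau \geq 0$. The limit is a complete connected flow $\cN_\tau$ of bounded curvature, moving by mean curvature as $\tau$ decreases, and $\cN_0$ is not flat. If it has boundary, then $w_0$ stays bounded, and we replace $w_0$ by $0$ in the translation.

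It remains to bound $\Psi$. Take $X_1 = (s_0e_1,t_0e_1,w_0)$ in Lemma \ref{lem:dens}. Integrating over the orbits,
\[
\Phi(\tau) = (4\pi\tau)^{-1/2}\int p_{s_0}(s)\,p_{t_0}(t)\,e^{-|w - w_0|^2/4\tau}\,d\haus^3.
\]
Here the integral is over the profile in $\{s,t > 0\}$, and $p_a$ is the probability density of $|ae_1 + \sqrt{2\tau}G|$ for a standard Gaussian $G \in \R^m$. By the local limit theorem for non-central $\chi^2$ variables, $p_{s_0}(s_\tau + \cdot)$ subconverges locally uniformly to the centered normal density of variance
\[
2\tau\lim\frac{s_0^2 + k\tau}{s_0^2 + 2k\tau}.
\]
The same holds for $t$, where the variance is $2\tau$. If the variance for $s$ is not $2\tau$, then $s_\tau = O(\sqrt k)$, and so $\nu_s = s\alpha \to 0$. In that case $\cN_\tau$ is translation invariant in $s$, and the variance does not affect the integral.

Fatou's lemma now gives $\Psi \leq 1.96$, and $\Psi \leq 1.46$ if there is boundary. By Lemma \ref{lem:flow}, $\cN_\tau$ is flat for $\tau > 0$, and hence also for $\tau = 0$. This is a contradiction.
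\end{proof}

The next lemma adapts the gradient estimate of Cheng-Yau \cite{CY}.

\begin{lemma}\label{lem:grad}
For large $m$, alternative (1) of Theorem \ref{thm:est} holds wherever $\min\{s,t\} \leq r/4$.
\end{lemma}

\begin{proof}
We estimate $\nu_s$ on $\Sigma$. The same proof estimates $\nu_t$ on $\Sigma$, which is $\nu_s$ on $\sigma\Sigma$ up to sign. Scale so that $r = \sqrt m$ at the given point. Let $U$ be the part of $\Sigma$ where $s,t,\rho$ are within $\sqrt m/20$ of their values there. By Lemma \ref{lem:curv}, $|A| + |\nabla A| \leq C$ on a neighborhood of $U$.

If this neighborhood reaches $L_-$, then $L_-$ has a collar there of absolute width, on which $\Sigma$ is a graph $\theta = \Theta(y,\rho)$ with $|D\Theta| + |D^2\Theta| \leq C$. On the collar, with $J = (1 + \rho^2|D\Theta|^2)^{1/2}$,
\begin{gather*}
(\nu_y,\nu_\rho) = \rho D\Theta/J, \quad \Delta\rho = \rho|D\Theta|^2/J^2, \\
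\nabla\log s \cdot \nabla\rho = -\alpha\nu_\rho, \quad |\nabla^2\rho| \leq C\rho.
\end{gather*}
Let $\psi$ equal $\rho$ on the inner half of the collar, a fixed smooth increasing function of $\rho$ on the outer half, and a constant on the rest of $U$. Let
\[
g = \alpha/\psi, \quad \cL = \Delta + 2\nabla\log(s\psi) \cdot \nabla.
\]
The function $g \geq 0$ is smooth, and is even across $\{s = 0\}$ and $L_-$. Since $\xi_1$ is harmonic and $\alpha\xi_1$ is a Jacobi field,
\[
\cL g = -Vg, \quad V = |A|^2 + (\Delta\psi + 2\nabla\log s \cdot \nabla\psi)/\psi.
\]
The formulas above give $|V| + |\nabla V| \leq C$.

Put $f = \log(g + \eps)$ and $u = |\nabla f|^2$. Then $\cL f = -u - V_\eps$, where $|V_\eps| \leq C$ and $|\nabla V_\eps| \leq C(1 + \sqrt u)$. On vectors orthogonal to the orbits we have $|\nabla^2s| \leq s\alpha|A| \leq Cs$. Also $|\nabla^2\psi| \leq C\psi$ and $\mathrm{Ric} \geq -C$. So Bochner's formula gives
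\begin{align*}
\tfrac12\cL u &\geq \frac{(\Delta f)^2}n + 2(\nabla\log s \cdot \nabla f)^2 + 2(\nabla\log\psi \cdot \nabla f)^2 + \nabla f \cdot \nabla\cL f - Cu \\
&\geq \frac{u^2}{2(n+4)} - \nabla f \cdot \nabla u - C(1 + u).
\end{align*}

Choose a cutoff $\varphi$ for $U$ which is a product of functions of $s$, $t$ and $\rho$. Take each factor to vary on scale $\sqrt m$, and to be constant where its variable is less than $\sqrt m/100$. Then $|\nabla\varphi| \leq C/\sqrt m$ and $|\cL\varphi| \leq C$. At a maximum of $\varphi^2u$ we have $\cL(\varphi^2u) \leq 0$. This is true even where $s\psi = 0$, because on even functions the singular terms become second derivatives with positive coefficients. At the maximum, therefore,
\[
\varphi^2u^2/m \leq C(1 + u) + C\varphi u^{3/2}/\sqrt m,
\]
which implies $\varphi^2u \leq Cm$.

Letting $\eps \to 0$, we get $|\nabla\log g| \leq C\sqrt m = Cm/r$ at the given point. If $|e_w| \leq |\nu_y|$ then $|e(\log\psi)| \leq C$, because $|\nu_y| \leq C\rho$ on the collar. Since $\nu_s = s\psi g$, the lemma follows.
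\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
It remains to treat $1/4 \leq s/t \leq 4$. We work with profiles, and set $\ell = r/k$ and $d = \dist(\cdot,Z)$. The profile of $\Sigma$ minimizes weighted area. At scale $\ell$ the normalized weight is smooth, uniformly in $m$. At scales $o(\ell)$ it tends to a constant.

First, $|A_0| \leq C/\min\{\ell,d\}$. Otherwise, point-picking produces a non-flat, multiplicity-one minimizer in Euclidean $\R^4$ with Euclidean area growth, whose boundary is empty or a plane. In the first case it is a hyperplane. In the second it is a half-hyperplane, by \cite{HS} applied to a tangent cone at infinity (compare \cite{E}). Either is a contradiction.

The positive functions $\nu_s$ and $-\nu_t$ vanish on $L$, and on $M$ they solve
\[
\Delta\nu_s + |A|^2\nu_s = k\nu_s/s^2, \quad \Delta\nu_t + |A|^2\nu_t = k\nu_t/t^2.
\]
On the profile, at scale $\min\{\ell,d\}$, these are elliptic equations with uniformly smooth coefficients.

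We claim there is an absolute $\eps_0 > 0$ so that (2) holds whenever $d \leq \eps_0\ell$. If not, there are points of $\Sigma$ with $d/\ell \to 0$, at which $|\nu_s/\nu_t|$ tends to $0$ or $\infty$. Rescale by $d$ about the nearest point of $Z$. The limit is a Euclidean minimizer, bounded by two half-planes which meet along the line $Z$. The convergence is smooth and of multiplicity one away from $Z$. By Lemma \ref{lem:cone}, the limit has density at most $3/4$ at infinity.

The limit is connected after removing $Z$. Indeed, a component without boundary would be stationary, and would have density at least one at infinity. A component bounded by only one of the half-planes would violate $\del^2 = 0$, as a two-dimensional flat chain cannot be supported on a line. So our points are joined to $\Gamma$ by Harnack chains of bounded length. On $\Gamma$ we have $\nu_s = -\nu_t$. The interior and boundary Harnack inequalities on $M$ now give a contradiction.

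Finally suppose $d \geq \eps_0\ell$. The Harnack and Schauder estimates give $|\nabla\log\nu_s| \leq C/\ell$ outside a collar of $L$ of width $\ell/C$. Inside the collar, their boundary versions give $|\nabla\log(\nu_s/\rho)| \leq C/\ell$, and we have $|\nu_y| \leq C\rho/\ell$. So (1) holds.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:eps}}

Fix $R > 0$. Let $T'$ have least mass in $\overline{B_R}$ among the integral currents with boundary $[L]$ which agree with $T$ outside $\overline{B_R}$. We will show that for large $m$, independent of $R$, one can take $T' = T$.

We regard invariant sets as subsets of the space of pairs $(y,\omega)$, where $y \in [0,\infty)^2$ and $\omega = (\rho,\theta) \in [0,\infty) \times [0,2\pi]$. Closures are taken in this space.

\begin{lemma}\label{lem:comp}
We can choose $T' = [H_+] + \del[E]$ with $E$ invariant, so that for some $\eps > 0$ we have $\{0 < \theta < \eps\} \subset E \subset \{\theta < 2\pi - \eps\}$ within $B_R$, and so that both $\overline E \setminus \overline{E_0}$ and $\overline{E^c} \setminus \overline{E_0^c}$ lie in $\{|X| < R\}$.
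\end{lemma}

\begin{proof}
Write $T' = [H_+] + \del(u[\R^{n+1}])$, where $u$ is an integer-valued $BV$ function equal to $1_{E_0}$ outside $B_R$. Mass is convex in $u$, so averaging $u$ over $O(m) \times O(m)$ does not increase it. By the coarea formula we can then replace the average by $\lfloor u + b\rfloor$ for a suitable $b \in (0,1)$. So we may assume $u$ is invariant.

Lift $u$ to the universal cover of $\R^{n+1} \setminus L$ by setting $\tilde u(\theta + 2\pi j) = u(\theta) - j$, and let $\tilde E = \{\tilde u \geq 1\}$. The perimeter of $\tilde E$ over $\overline{B_R}$ equals $||T'||(\overline{B_R})$. Outside $B_R$ we have $\tilde E = E_0 \cup \{\theta \leq 0\}$.

Let $f$ be an affine function of $(\xi,\eta)$ with $\theta \leq f$ on $E_0 \cap B_R$. The helicoids $\{\theta = f + \mathrm{const}\}$ form a minimal foliation of the cover. Their unit normal is divergence-free and orthogonal to $\del_\rho$. By the divergence theorem, deleting from $\tilde E$ the part over $B_R$ where $\theta > f$ does not increase perimeter.

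Doing this for countably many $f$, we cut $\tilde E$ off at the infimum of all such $f$. This infimum is invariant, upper semi-continuous, and less than $2\pi$. By strict convexity of the ball, it equals $\Theta$ on $L \cap \del B_R$. Now perform the $\sigma$-symmetric operation from below. The result projects to a minimizer $[H_+] + \del[E]$, which has the required properties near $H_+$ and at $L \cap \del B_R$. At the other points of $\del B_R$ they follow from the convex hull property, which gives $\spt T' \cap \del B_R \subset M$.
\end{proof}

Inside $B_R$, the hypersurface $\del E$ is smooth where $s,t > 0$, since its profile is a three-dimensional minimizer. By \cite{HS}, near $L \cap B_R$ it is a smooth graph in the $\theta$ direction. Any invariant minimal graph $\theta = \Theta(y,\rho)$ which is smooth up to $L$ satisfies
\[
\dv\big((st)^k\rho^2D\Theta/\sqrt{1 + \rho^2|D\Theta|^2}\big) = 0.
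\]
By reflection it extends evenly in $\rho$, and at $\rho = 0$ the equation becomes
\begin{equation}\label{eqn:bdry}
\Delta_y\Theta + 3\del_\rho^2\Theta + k(\del_s\Theta/s + \del_t\Theta/t) = 0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove $E \subset \overline{E_0}$. Applying this also to the complement of $\sigma E$ gives $T' = T$, so $T$ is minimizing. Theorem \ref{thm:con} then gives the result for odd $n$, and for even $n$ we take the product with a line. Suppose then that $E \not\subset \overline{E_0}$.

\vspace{3mm}
\emph{Step 1: the two-point function.} We will choose a large $N \geq 4$ and then a small $c > 0$, both depending only on $C_0$. Put $\delta = c^3/18$. Fix a smooth convex $\chi$, with $\chi = 0$ on $(-\infty,0]$ and $\chi' = 1$ on $[1/2,\infty)$. Below, $C$ is absolute, while $C_1$ may depend on $N$ and $c$ but not on $m$.

Given $y = (s,t)$, $y' = (s',t')$ and $a > 0$, let
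\[
v_1 = s' - s, \quad v_2 = t - t', \quad u_1 = s + s' - 2a, \quad u_2 = t + t' - 2a.
\]
When these and $t'$ are positive, and $\lambda_1,\lambda_2 \geq \delta$ satisfy $\lambda_1 + \lambda_2 = 1$, define
\[
W = c\log a + \sum_{i=1}^2\lambda_i\log\frac{u_iv_i}{\lambda_i^2} - \chi\Big(\log\frac t{Nt'}\Big).
\]
Without the restriction $\lambda_i \geq \delta$, the maximum of the sum over $\lambda$ would be twice the logarithm of \eqref{eqn:model}. We maximize $W$ over all $y,y',a,\lambda$ and $\omega$ with
\[
(y,\omega) \in \overline E, \quad (y',\omega) \in \overline{E_0^c}.
\]

Such configurations exist, near any point of $E \setminus \overline{E_0}$. For each of them, Theorem \ref{thm:con}(3) implies $(y,\omega) \notin \overline{E_0}$. So $(y,\omega)$ lies in $\{|X| < R,\ 0 < \theta \leq 2\pi - \eps\}$, and Theorem \ref{thm:con}(4) bounds $s'$. Moreover $W \to -\infty$ if any of $a, u_i, v_i, t'$ tends to zero. Hence the maximum is attained. From now on we work at a maximum point.

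\vspace{3mm}
\emph{Step 2: first-order conditions.} Write $p = -D_yW = (P,-Q)$ and $p' = D_{y'}W = (P',-Q')$. Let $h \geq 0$ be the value of $\chi'$. Then $Q = Q_0 - h/t$ and $Q' = Q_0' - h/t'$, where
\begin{align*}
P &= \lambda_1\Big(\frac1{v_1} - \frac1{u_1}\Big) = \frac{2\lambda_1(s-a)}{u_1v_1}, &
P' &= \lambda_1\Big(\frac1{v_1} + \frac1{u_1}\Big) = \frac{2\lambda_1(s'-a)}{u_1v_1}, \\
Q_0 &= \lambda_2\Big(\frac1{v_2} + \frac1{u_2}\Big) = \frac{2\lambda_2(t-a)}{u_2v_2}, &
Q_0' &= \lambda_2\Big(\frac1{v_2} - \frac1{u_2}\Big) = \frac{2\lambda_2(t'-a)}{u_2v_2}.
\end{align*}
Since $P' > 0$, the point $(y',\omega)$ lies on $M$, and $p'$ is a positive multiple of $\nu_y$ (or of $D_y\Theta$, if $\rho = 0$). So $Q' > 0$. It follows that $s',t' > a$. It also follows that $Q > 0$, and hence that $(y,\omega) \in \del E$.

If $h > 0$, then $t > Nt'$ and $u_2 \geq v_2 \geq t/2$, so
\begin{equation}\label{eqn:h}
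h/t' \leq Q_0' \leq 8\lambda_2t'/t^2.
\end{equation}
Thus $h < 1$, and in all cases $t \leq 2Nt'$.

We claim $s > 0$. If $s = 0$, then $\del_sW = -P > 0$. Let $y'$ vary smoothly with $\omega$, so as to stay on $M$. We find that the tangent cone of $E$ at our point lies in a set $\{|\xi| \leq f\}$, with $f$ linear in the other variables. If $\rho > 0$ this is impossible, because a non-empty minimizing cone contained in a half-space equals that half-space. If $\rho = 0$ it is impossible because $E$ is a smooth domain in the coordinates $(\xi,\eta,\rho,\theta)$.

Let $b_i = 2\lambda_ia/u_i$. The equation $\del_aW = 0$ reads $b_1 + b_2 = c$. The midpoint of $y$ and $y'$ has coordinates $\bar y_i = a(1 + \lambda_i/b_i)$. One of these is at least $a/2c$. So, with $r' = \max\{s',t'\}$,
\begin{equation}\label{eqn:a}
a \leq 4Ncr'.
\end{equation}

The quantity we will gain is
\[
\cG := \Big(\frac{P'}{s'} - \frac{Q'}{t'}\Big) - \Big(\frac Ps - \frac Qt\Big) = \frac{b_1}{ss'} + \frac{b_2}{tt'} + h\Big(\frac1{t'^2} - \frac1{t^2}\Big).
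\]
We have $\cG \geq b_i/\bar y_i^2$ for each $i$. Taking the index with $b_i \geq c/2$, for which $\bar y_i \leq 3a/c$, gives the first of the bounds
\begin{equation}\label{eqn:G}
\cG \geq \frac\delta{a^2}, \qquad \cG \geq \frac h{2t'^2}, \qquad \cG \geq \frac{b_j}{4a^2} \ \text{ if } \lambda_j = \delta.
\end{equation}
The second is immediate. The third follows from the first if $b_j \leq \delta$, and from $\bar y_j \leq 2a$ otherwise.

Finally let $\kappa_i = \lambda_i^2/(u_iv_i)$, so that
\[
P'^2 - P^2 = 4\kappa_1, \quad Q_0^2 - Q_0'^2 = 4\kappa_2.
\]
Along $\lambda_1 + \lambda_2 = 1$ we have $dW/d\lambda_1 = \log(\kappa_2/\kappa_1)$. Therefore
\begin{equation}\label{eqn:kappa}
\text{either } \kappa_1 = \kappa_2, \text{ or } \lambda_j = \delta \text{ for the index } j \text{ with the larger } \kappa_j.
\end{equation}

\vspace{3mm}
\emph{Step 3: the lengths of $p$ and $p'$.} Let $\mathcal D = \big||p| - |p'|\big|$. We claim that
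\begin{equation}\label{eqn:D}
(\mathcal D + \mathcal D^2/P')/r' \leq C(Nc + 1/N)\,\cG,
\end{equation}
and that $\mathcal D = 0$ if $1/4 \leq s'/t' \leq 4$ and $1/C_0 \leq P'/Q' \leq C_0$.

We have $\mathcal D \leq \mathcal D_0 + \mathcal D_1$, where
\[
\mathcal D_0 = \big||(P,Q_0)| - |(P',Q_0')|\big|, \quad \mathcal D_1 = \frac ht + \frac h{t'}\min\Big\{1,\frac{Q_0'}{P'}\Big\}.
\]
If $\kappa_1 = \kappa_2$, then $\mathcal D_0 = 0$. Otherwise take $j$ as in \eqref{eqn:kappa}. The sum of the two lengths is at least $\lambda_j/v_j$, so
\[
\mathcal D_0 \leq 4\kappa_jv_j/\lambda_j = 2b_j/a \leq \min\{8a\cG,\ 2c/a\}.
\]
By \eqref{eqn:a}, $\mathcal D_0/r' \leq 32Nc\,\cG$. If $j = 1$, then $\mathcal D_0^2 \leq 4\kappa_1 \leq P'^2$, so $\mathcal D_0^2/P' \leq \mathcal D_0$. If $j = 2$, then $\lambda_1 \geq 1/2$, so $P'r' \geq 1/2$ and $\mathcal D_0^2/(P'r') \leq 32c\,\cG$. This proves \eqref{eqn:D} for $\mathcal D_0$.

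For $\mathcal D_1$ we may assume $h > 0$. We then have
\begin{equation}\label{eqn:QP}
\frac{Q_0'}{P'r'} \leq \frac{16}{Nt'}.
\end{equation}
Indeed, if $\kappa_1 \geq \kappa_2$ then $P' \geq 2\sqrt{\kappa_2} \geq 2\lambda_2/t$, and otherwise $P'r' \geq 1/2$. In both cases \eqref{eqn:QP} follows from \eqref{eqn:h}. Since $\mathcal D_1 \leq 2h/t' \leq 2Q_0'$, we obtain
\[
(\mathcal D_1 + \mathcal D_1^2/P')/r' \leq Ch/(Nt'^2) \leq C\cG/N.
\]
This proves \eqref{eqn:D}.

Now suppose $s'/t'$ and $P'/Q'$ lie in the stated ranges. If $N > 64C_0$, then \eqref{eqn:QP} forces $h = 0$. So
\[
\frac{P'}{Q'} = \frac{\kappa_1}{\kappa_2} \cdot \frac{\lambda_2}{\lambda_1} \cdot \frac{s'-a}{t'-a}.
\]
By \eqref{eqn:a}, the last factor lies in $[1/8,8]$ when $Nc$ is small. If $\kappa_1 \neq \kappa_2$, then \eqref{eqn:kappa} makes $P'/Q'$ or its reciprocal at least $1/16\delta$. This exceeds $C_0$ when $c$ is small. So $\kappa_1 = \kappa_2$, and $\mathcal D = 0$.

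\vspace{3mm}
\emph{Step 4: second-order conditions.} Assume first that $\rho > 0$, and use the Euclidean coordinates $(y,w)$. Near our two points write $E = \{U > 0\}$ and $E_0 = \{U_0 > 0\}$, with smooth defining functions. Absorbing the Lagrange multipliers, which are positive, we have
\[
DU = (p,\zeta), \quad DU_0 = (p',\zeta)
\]
for a common $\zeta \in \R^2$. If $e = (\dot y,\dot w)$ is tangent to $\del E$ and $e' = (\dot y',\dot w)$ is tangent to $M$, then
\begin{equation}\label{eqn:second}
W''(\dot y,\dot y') + D^2U(e,e) - D^2U_0(e',e') \leq 0.
\end{equation}
Here $W''$ is the second derivative of $W$ in the direction $(\dot y,\dot y')$, with $a$ and $\lambda$ fixed.

Let hats denote unit vectors, with $\hat\zeta$ arbitrary if $\zeta = 0$. Let $O$ be the rotation of the $y$-plane taking $\hat p$ to $\hat p'$. Given $e$, we set
\begin{equation}\label{eqn:couple}
\dot y' = O\dot y + \mu e_s, \quad \mu = (|p| - |p'|)(\hat p \cdot \dot y)/P'.
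\end{equation}
Then $p' \cdot \dot y' = p \cdot \dot y$, so $e'$ is tangent to $M$. We apply this to the orthonormal basis
\[
e_1 = (\hat p^\perp,0), \quad e_2 = (0,\hat\zeta^\perp), \quad e_3 = (|\zeta|\hat p,-|p|\hat\zeta)/|DU|.
\]
The vectors $e_1'$, $e_2'$ and $f = (|\zeta|\hat p',-|p'|\hat\zeta)/|DU_0|$ form an orthonormal basis for the profile of $M$. Projecting $e_3'$ to the tangent space, where it already lies, gives
\[
e_3' = (\cos\phi)f + \mu e_s^\top, \quad \text{where } |DU_0||\sin\phi| \leq \mathcal D, \quad |\mu| \leq \mathcal D/P'.
\]
Here $\phi$ is the angle between the vectors $(|p|,|\zeta|)$ and $(|p'|,|\zeta|)$.

If $\mathcal D = 0$, then $e_3' = f$. If $\mathcal D \neq 0$, then by Step 3 alternative (1) of Theorem \ref{thm:est} holds at $(y',\omega)$, with $\Lambda = C_0k/r' + 1/s'$. Both $f$ and $e_s^\top$ are admissible vectors there. So
\[
|D^2U_0(f,f)| \leq \Lambda|DU_0|, \quad |D^2U_0(e_s^\top,f)| \leq \Lambda P', \quad |D^2U_0(e_s^\top,e_s^\top)| \leq \Lambda P'.
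\]
Hence $D^2U_0(e_3',e_3')$ differs from $D^2U_0(f,f)$ by at most $\Lambda(3\mathcal D + \mathcal D^2/P')$.

By minimality, the tangential traces of $D^2U$ and $D^2U_0$ are $-k(P/s - Q/t)$ and $-k(P'/s' - Q'/t')$. Summing \eqref{eqn:second} over the basis yields
\begin{equation}\label{eqn:master}
k\cG \leq \sum_{i=1}^3|W''(\dot y_i,\dot y_i')| + 4\Lambda(\mathcal D + \mathcal D^2/P').
\end{equation}

The same inequality holds if $\rho = 0$. In the coordinates $(y,\rho,\theta)$, take $U_0 = \zeta(\Theta - \theta)$, and define $U$ in the same way from the graph function of $\del E$. Here $\zeta > 0$ is the common multiplier. We use \eqref{eqn:second} for the direction $\sqrt3\,\del_\rho$, and for $\dot y = \hat p^\perp, \hat p$ with $\dot\theta = p \cdot \dot y/\zeta$ and $\dot y'$ given by \eqref{eqn:couple}. Equation \eqref{eqn:bdry} supplies the traces. Letting $\rho \to 0$ in Theorem \ref{thm:est}, and using Step 3, either $\mathcal D = 0$ or $|D_y\del_s\Theta| \leq 2\Lambda\,\del_s\Theta$. So the terms containing $\mu$ total at most $2\Lambda(2\mathcal D + \mathcal D^2/P')$, and \eqref{eqn:master} follows.

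\vspace{3mm}
\emph{Step 5: conclusion.} The formulas of Step 2 give
\begin{gather*}
\mathcal D \leq |p - p'| \leq 2/a, \quad P' \geq \delta/v_1, \quad Q \geq \delta/2v_2, \\
u_i \geq \delta a, \quad v_1 \leq u_1 + 2a \leq C_1u_1.
\end{gather*}
Therefore
\[
|O - \mathrm{Id}| \leq \frac{2|p - p'|}{\max\{|p|,|p'|\}} \leq \frac{C_1\min\{v_1,v_2\}}a, \quad |\mu| \leq \frac{C_1v_1}a.
\]
So along each direction in \eqref{eqn:master}, we have $|\dot v_i|/v_i + |\dot u_i|/u_i \leq C_1/a$ and $|\dot t|/t + |\dot t'|/t' \leq 2/a$. It follows that $|W''| \leq C_1/a^2$. Since $s' \geq a$ and $P's' \geq \delta$, we also have $(\mathcal D + \mathcal D^2/P')/s' \leq C_1/a^2$.

Insert these bounds and \eqref{eqn:D} into \eqref{eqn:master}, and use $\cG \geq \delta/a^2$. We get
\[
k \leq C_1 + CC_0(Nc + 1/N)\,k.
\]
Choose $N$ and then $c$ so that the last term is at most $k/2$, and so that the requirements of Step 3 hold. For $k > 2C_1$ we have a contradiction.
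\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Dilate the current of Theorem \ref{thm:main} by factors tending to zero. The dilates converge to $2[H_+] + [H_-]$, their supports converge locally to $\Pi$, and they have singular points tending to the origin. This proves (1).

If $n$ is odd, we may assume the whole singular set lies in $B_{\min\{\eps,1\}}$. Intersect $\spt T$ with a generic ball of radius greater than $2$, and round off the corner along $L$. This gives a compact piece of $\spt T$ with smooth boundary, which contains $\spt T \cap B_1$. The restriction of $T$ to this piece is minimizing, which proves (2).
\end{proof}

\end{document}
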